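# Cancellation among the zeta zeros: beyond the von Koch–Schoenfeld bound in the prime number theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the Riemann hypothesis, the best known bound for $|\psi(x)-x|$ is asymptotic to $\sqrt x\log^2x/(8\pi)$. This is exactly what the triangle inequality gives in the explicit formula. Assuming only the Riemann hypothesis, we prove that the zeros cancel enough to beat this bound for every large $x$. The main ingredient is a nontrivial estimate for $\sum_{0<\gamma\le T}x^{i\gamma}$ when $T^2\le x\le T^{5/2-\varepsilon}$, beyond the range of the Landau–Gonek formula. The same estimate improves the best known bound for gaps between consecutive primes.

## 1. Introduction

### 1.1 Previous results

The known pointwise bounds for $\psi(x)-x$ estimate the sum $\sum_\rho x^\rho/\rho$ term by term. Fiori and Jaskari [FJ] do this explicitly for the Korobov–Vinogradov region and for OpenAI's zero-free half-plane $\Re s>7/8$ [O]. The strongest possible input to this method is the Riemann hypothesis (RH), a proof of which was announced in November 2026 [A].

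**We assume RH throughout.** We use nothing from the announced proof. Given that proof, all our theorems are unconditional.

Write $\rho=\frac12+i\gamma$, and let $N(T)\sim\frac{T}{2\pi}\log T$ count the zeros with $0<\gamma\le T$. Then (see §6)
$$\psi(x)-x=-2\sqrt x\;\Im\sum_{0<\gamma\le\sqrt x}\frac{x^{i\gamma}}{\gamma}+O(\sqrt x\log x).\tag{1.1}$$
Von Koch [K] proved in 1901 that $\psi(x)-x\ll\sqrt x\log^2x$. Schoenfeld [S] proved in 1976 that
$$|\psi(x)-x|<\frac1{8\pi}\sqrt x\log^2x\qquad(x\ge73.2).$$
Later work, such as that of Lee and Nosal [LN], improves only the lower order terms. Since $2\sum_{0<\gamma\le\sqrt x}1/\gamma\sim\log^2x/(8\pi)$, no termwise estimate of (1.1) can lower the leading term. To do so one needs cancellation in
$$S(x,T)=\sum_{0<\gamma\le T}x^{i\gamma}$$
for every $x$, at heights $T=x^{1/A}$ with $A>2$.

The Landau–Gonek formula [Go] is weaker than the trivial bound $|S(x,T)|\le N(T)$ once $x\ge T^2$. Conjectures in this range are discussed in [FSZ]. Better bounds for $\psi(x)-x$ are known outside an exceptional set of $x$ [Ga], and for all $x$ under pair correlation conjectures [GM, HB]. To my knowledge, none was known for all $x$ on RH alone.

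Cramér's bound $p_{n+1}-p_n\ll\sqrt{p_n}\log p_n$ meets the same obstacle at $A=2$. Carneiro, Milinovich and Soundararajan [CMS] obtained the asymptotic constant $21/25$, and numerical optimization of their method gives about $0.836$ [CPL].

### 1.2 New results

**Theorem 1.** *Assume RH. For all sufficiently large $x$,*
$$|\psi(x)-x|<\frac{143}{144}\cdot\frac{\sqrt x\log^2x}{8\pi},\qquad|\pi(x)-\operatorname{li}(x)|<\frac{143}{144}\cdot\frac{\sqrt x\log x}{8\pi}.$$

**Theorem 2.** *Assume RH. Then*
$$\limsup_{n\to\infty}\frac{p_{n+1}-p_n}{\sqrt{p_n}\log p_n}<\frac45.$$

Both follow from our main result. For $2\le A<5/2$ put
$$c(A)=\min\left\{\left(1-\frac{3(5-2A)^2}{8(11-2A)}\right)^{1/2},\ \ 1-\frac{(7-3A)(A-1)}{3(5A-3)}\right\}.$$
Thus $c(A)<1$ throughout this range, and $c(2)=20/21$.

**Theorem 3.** *Assume RH and fix $2\le A<5/2$. If $T\to\infty$ and $\log x/\log T\to A$, then*
$$|S(x,T)|\le(c(A)+o(1))N(T).$$
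*Likewise, for every fixed Schwartz function $w$,*
$$\Big|\sum_{\gamma>0}w\Big(\frac{\gamma}{2\pi T}\Big)x^{i\gamma}\Big|\le\Big(c(A)\int_0^\infty|w|+o(1)\Big)T\log T.\tag{1.2}$$

The trivial bound is asymptotically attained exactly when almost all ordinates lie close to an arithmetic progression whose step is $1/A$ times their mean spacing. Theorem 3 rules this out. For example, at most a proportion $41/42+o(1)$ of the ordinates up to $T$ lie within $o(1/\log T)$ of any one progression of step $\pi/\log T$.

The known correlation statistics of the zeros do not exclude such configurations. For every step at most half the mean spacing, there is a lattice point process with the same band-limited correlations as the sine process [LR].

We do not prove $\psi(x)-x=o(\sqrt x\log^2x)$, and we do not compute the threshold in Theorem 1. The numerical savings are not optimized.

### 1.3 The method

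Let
$$X(t)=\exp\Big(\frac{i\pi}4-it\log\frac t{2\pi e}\Big),$$
which is asymptotically the factor in the functional equation of $\zeta(\frac12+it)$. For small $k$ and $d$, the explicit formula turns $\sum X(\gamma)(k/d)^{i\gamma}$ into a sum over primes with the linear phase $nk/d$. That sum has a main term. Inserting $x^{i\gamma}$ changes the phase to $xk/(dn)$, and exponential sum methods then give a power saving on average over $k$ and $d$.

We therefore obtain a function $F$ on the zeros that correlates with $1$, while $\sum x^{i\gamma}F(\gamma)$ is small. Hence
$$\sum x^{i\gamma}\approx\sum x^{i\gamma}\big(1-\lambda F(\gamma)\big),$$
and for a suitable $\lambda$ the weight $1-\lambda F$ has mean square less than $1$. The function $F$ and the computation of its mean are modelled on the mollified discrete moments of Conrey, Ghosh and Gonek [CGG]; see also [BH]. Sums like those in Lemma 4 with $j=1$ are also studied in [DHP].

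**Notation.** Put $e(z)=e^{2\pi iz}$ and $L=\log T$. We write $n\sim N$ for $N<n\le2N$. A quantity is *negligible* if it is $O(T^{-B})$ for every $B$. Until the end of §5, $w$ is a fixed function in $C_c^\infty((0,\infty))$, and
$$\langle f\rangle=\langle f\rangle_w=\frac1{TL}\sum_{\gamma>0}w\Big(\frac\gamma{2\pi T}\Big)f(\gamma).$$
The formula for $N(T)$ gives $\langle1\rangle=\int w+o(1)$. Implied constants may depend on all fixed data.

## 2. A twisted explicit formula

For $g\in C_c^\infty(\mathbb R)$ and $H(t)=\int g(u)e^{itu}\,du$, the Guinand–Weil formula [IK, §5.5] reads
$$\sum_\gamma H(\gamma)=H(\tfrac i2)+H(-\tfrac i2)+\frac1{2\pi}\int H(t)\Omega(t)\,dt-\sum_n\frac{\Lambda(n)}{\sqrt n}\big(g(\log n)+g(-\log n)\big).\tag{2.1}$$
Here $\Omega(t)=\Re\frac{\Gamma'}{\Gamma}(\frac14+\frac{it}2)-\log\pi$. For $j\in\{0,1,2\}$ and $v>0$ define
$$I(v)=\frac1{2\pi}\int_0^\infty w\Big(\frac t{2\pi T}\Big)X(t)^jv^{it}\,dt.$$
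Let $J(v)$ be the same integral with the extra factor $\Omega(t)$.

**Lemma 4.** *Uniformly for $T^{-4}\le y\le T^4$, up to a negligible error,*
$$TL\,\langle X^jy^{it}\rangle=J(y)-\sum_{n\le T^8}\frac{\Lambda(n)}{\sqrt n}\big(I(yn)+I(y/n)\big).$$

*(a) If $j=0$, then $I(1)=T\int w$ and $J(1)=TL\int w+O(T)$. Both $I(v)$ and $J(v)/L$ are $\ll_BT(1+T|\log v|)^{-B}$.*

*(b) If $j=1$ or $2$, then $I(v)$ and $J(v)$ are negligible unless $v\asymp T^j$. In that range $J(v)\ll L\sqrt T$ and*
$$I(v)=c_j\,v^{1/(2j)}\,w(v^{1/j}/T)\,e(jv^{1/j})+O(T^{-1/2}),\qquad c_1=1,\quad c_2=\frac{e^{i\pi/4}}{\sqrt2}.$$

*Proof.* Substituting $t=2\pi T\tau$ gives
$$I(v)=Te^{ij\pi/4}\int w(\tau)e(Tf(\tau))\,d\tau,\qquad f(\tau)=\tau\log(v/T^j)-j\tau(\log\tau-1).$$
Here $f'(\tau)=\log(v/T^j)-j\log\tau$. Repeated integration by parts gives (a) and the first assertion of (b).

For $j\ge1$ the stationary point is $\tau_0=v^{1/j}/T$, with $f(\tau_0)=j\tau_0$ and $f''(\tau_0)=-j/\tau_0$. The stationary phase formula gives the rest of (b). The same arguments apply to $J$, because $\Omega(2\pi T\tau)-L$ and all its $\tau$-derivatives are bounded on the support of $w$.

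Now let $h(t)=w(t/2\pi T)X(t)^jy^{it}$, extended by zero to $t\le0$. Then $h(t)=\int g(u)e^{itu}\,du$ with $g(u)=I(ye^{-u})$. For $|u|\ge7L$ we have $|\log(ye^{-u}/T^j)|\ge|u|/7$, so $g$, $g'$ and $g''$ are $\ll_B(T|u|)^{-B}$ there.

Fix a smooth function $\theta$ equal to $1$ on $[-7,7]$ and supported in $[-8,8]$. Apply (2.1) to $g(u)\theta(u/L)$. Its transform satisfies
$$H(t)=h(t)+O_B\big(T^{-B}(1+t^2)^{-1}\big)\qquad(t\in\mathbb R).$$
Moreover,
$$H(\pm\tfrac i2)=\frac1{2\pi}\int h(t)\int\theta(u/L)e^{\mp u/2-itu}\,du\,dt.$$
This is negligible, since the inner integral is $\ll_BT^5|t|^{-B}$ and $t\asymp T$. Removing $\theta$ from the terms with $T^7<n\le T^8$ is also negligible. ∎

## 3. The test function and its moments

Fix $\varepsilon>0$ and a closed convex polygon of positive area
$$\mathcal R\subset\{(\kappa,\delta):\ \kappa,\delta\ge0,\ \kappa+\delta\le\tfrac12-\varepsilon\}.$$
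Let $\mathcal S$ be the set of pairs of coprime positive integers $(k,d)$ with $d$ squarefree and $(\log k/L,\log d/L)\in\mathcal R$. Thus $kd\le T^{1/2-\varepsilon}$ on $\mathcal S$. Define
$$b(k,d)=-\frac{\mu(d)\,d}{\varphi(d)\sqrt{kd}},\qquad F(t)=\frac{X(t)}L\sum_{(k,d)\in\mathcal S}b(k,d)\Big(\frac kd\Big)^{it}.$$
Let $\ell_1(\delta)$ be the length of the section of $\mathcal R$ with $\delta$ fixed, and $\ell_2(\kappa)$ the length of the section with $\kappa$ fixed. Put
$$V_1=\operatorname{area}(\mathcal R),\qquad V_2=V_1-\int\ell_1(\delta)^2\,d\delta+\int\ell_2(\kappa)^2\,d\kappa.$$
Since $\ell_1\le\frac12$, we have $V_2>0$.

**Proposition 5.** *We have $\langle F\rangle=V_1\int w+o(1)$ and $\langle|F|^2\rangle=V_2\int w+o(1)$.*

*Proof.* **The weights.** Möbius inversion gives, for $K\ge1$,
$$\sum_{k\le K,\ (k,d)=1}\frac1k=\frac{\varphi(d)}d\log K+O\Big(\sum_{f\mid d}\frac{\log2f}f\Big).$$
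Multiply by $\mu^2(d)d/\varphi(d)^2$ and sum over $d\le D$. The errors total $O(\log 2D)$, and $\sum_{d\le D}\mu^2(d)/\varphi(d)=\log D+O(1)$. Hence, for fixed $\kappa,\delta\ge0$,
$$\sum_{\substack{k\le T^\kappa,\ d\le T^\delta\\(k,d)=1}}b(k,d)^2=\kappa\delta L^2+O(L).\tag{3.1}$$
So the measure giving mass $b(k,d)^2/L^2$ to $(\log k/L,\log d/L)$, for $(k,d)=1$, converges to Lebesgue measure on the quadrant. In particular
$$\sum_{\mathcal S}b(k,d)^2=(V_1+o(1))L^2.\tag{3.2}$$

**The second moment.** Expand $|F|^2$ and apply Lemma 4(a) with $y=kd'/(dk')$. Each of $y$, $yn$, $y/n$ is a fraction whose numerator or denominator is at most $T^{1-2\varepsilon}$. Unless it equals $1$, its logarithm is $\gg T^{-1+2\varepsilon}$ in absolute value, and the term is negligible. Therefore
$$\langle|F|^2\rangle=\Big(V_1-\frac{2P}{L^3}\Big)\int w+o(1),\qquad P=\sum_n\frac{\Lambda(n)}{\sqrt n}\sum_{\substack{(k,d),(k',d')\in\mathcal S\\k'/d'=nk/d}}b(k,d)b(k',d').$$
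For $n=p^r$ there are two cases.

- If $p\nmid d$, then $(k',d')=(p^rk,d)$, and the term equals $\dfrac{\log p}{p^r}\,b(k,d)^2$.
- If $p\mid d$, then $d=pd'$ and $k'=p^{r-1}k$ with $p\nmid kd'$. The term equals $-\dfrac p{p-1}\cdot\dfrac{\log p}{p^r}\,b(k,d')^2$.

By (3.1), discarding $r\ge2$ and replacing $p/(p-1)$ by $1$ costs $O(L^2)$. Dropping the conditions $p\nmid d$ and $p\nmid kd'$ costs $O(L^2\log L)$, because $\sum_{p\mid m}(\log p)/p\ll\log L$ for $m\le T$.

By Mertens' theorem, the measure giving mass $(\log p)/(pL)$ to $s=\log p/L$ converges to Lebesgue measure on $s\ge0$. Together with (3.1), this shows that $P/L^3$ tends to
$$\operatorname{vol}\{s\ge0,\ (\kappa,\delta),(\kappa+s,\delta)\in\mathcal R\}-\operatorname{vol}\{s\ge0,\ (\kappa,\delta),(\kappa,\delta+s)\in\mathcal R\},$$
where the volumes are taken in $(\kappa,\delta,s)$-space. This equals $\frac12\int\ell_1^2-\frac12\int\ell_2^2$, as required.

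**The first moment.** Apply Lemma 4(b) with $j=1$ and $y=k/d\in[T^{-1/2},T^{1/2}]$. Only the terms $I(yn)$ survive. Their error terms total $O(y^{-1/2})$ for each pair $(k,d)$. Since $-b(k,d)\sqrt y=\mu(d)/\varphi(d)$,
$$TL^2\langle F\rangle=\sum_{(k,d)\in\mathcal S}\frac{\mu(d)}{\varphi(d)}\sum_n\Lambda(n)\,e\Big(\frac{nk}d\Big)w\Big(\frac{nk}{dT}\Big)+O(T^{1/2}L^3).$$
The terms with $(n,d)>1$ can be absorbed in the error. For the others use
$$e(nk/d)=\frac1{\varphi(d)}\sum_{\chi\bmod d}\tau(\bar\chi)\chi(nk).$$
The principal character has Gauss sum $\mu(d)$. By the prime number theorem and (3.2), it contributes
$$T\Big(\int w+o(1)\Big)\sum_{\mathcal S}\frac{\mu^2(d)\,d}{k\,\varphi(d)^2}=TL^2\Big(V_1\int w+o(1)\Big).$$

It remains to bound the nonprincipal characters. If $\chi$ has conductor $q>1$, write $d=qr$. Then $|\tau(\chi)|=\sqrt q$, since $d$ is squarefree. Replacing each $\chi$ by its primitive character costs $O(T^{1/2}L^3)$ in total.

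Put $\psi^*(Y,\chi)=\max_{z\le Y}|\sum_{n\le z}\Lambda(n)\chi(n)|$. By partial summation, the contribution of given $k,r$ and of $q\sim Q$ is
$$\ll\frac L{\varphi(r)^2Q^{3/2}}\sum_{q\sim Q}\frac q{\varphi(q)}\sum_{\chi\bmod q}^{*}\psi^*(Y,\chi),\qquad Y\asymp\frac{TQr}k,\tag{3.3}$$
where the star on the sum denotes primitive characters. Vaughan's mean value theorem [D, Ch. 28] bounds the double sum by
$$O\big((Y+Y^{5/6}Q+Y^{1/2}Q^2)\log^4(QY)\big).$$
Since $kQ\le T^{1/2-\varepsilon}$, we have $Y/Q^3\gg T^{2\varepsilon}$. So (3.3) is
$$\ll L^5\,\frac{Tr}{k\,\varphi(r)^2}\big(Q^{-1/2}+T^{-\varepsilon/3}\big).$$
Now $\sum_{k,r\le T}r/(k\varphi(r)^2)\ll L^2$, so the dyadic values $Q>L^{20}$ contribute $o(T)$. For $Q\le L^{20}$, the Siegel–Walfisz theorem gives $\psi^*(Y,\chi)\ll YL^{-100}$, and these values also contribute $o(T)$. ∎

## 4. The twisted means are small

Let $x=T^{2+a+o(1)}$ with $0\le a<\frac12$ fixed. For small $\varepsilon$ we use the triangle
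$$\mathcal R_1=\{\kappa\ge0,\ \ \delta\ge\kappa+a+\varepsilon,\ \ \kappa+\delta\le\tfrac12-\varepsilon\}$$
and, when $a<\frac13$, the rectangle
$$\mathcal R_2=\Big[0,\frac{1-3a}6-\varepsilon\Big]\times\Big[0,\frac{1+a}3-\varepsilon\Big].$$
Both satisfy the condition of §3.

**Proposition 6.** *For $\mathcal R=\mathcal R_1$ or $\mathcal R_2$ we have $\langle x^{it}F\rangle=o(1)$. For $\mathcal R=\mathcal R_2$ we also have $\langle x^{it}F^2\rangle=o(1)$.*

### 4.1 Two exponential sum estimates

*Van der Corput's test* [IK, §8.3]. If $f$ is real and $|f''|\asymp\Phi/M^2$ on $[M,2M]$, where $M\ge1$, then over any subinterval
$$\sum_me(f(m))\ll\Phi^{1/2}+M\Phi^{-1/2}.\tag{4.1}$$

*The Robert–Sargos theorem* [RS, Theorem 1]. Fix real numbers with $\alpha(\alpha-1)\beta_1\beta_2\ne0$. Let $\Phi>1$ and $|u(m_1,m_2)|,|v(m)|\le1$, and put $Z=M_1M_2M$. Then for every $\epsilon>0$,
$$\begin{aligned}&\sum_{m_1\sim M_1}\sum_{m_2\sim M_2}\sum_{m\sim M}u(m_1,m_2)v(m)\,e\Big(\Phi\,\frac{m_1^{\beta_1}m_2^{\beta_2}m^\alpha}{M_1^{\beta_1}M_2^{\beta_2}M^\alpha}\Big)\\&\qquad\ll Z^{1+\epsilon}\Big\{\Big(\frac\Phi{ZM}\Big)^{1/4}+\Big(\frac MZ\Big)^{1/4}+M^{-1/2}+\Phi^{-1/2}\Big\}.\end{aligned}\tag{4.2}$$
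A variable that takes only the value $1$ is covered by rescaling it to $2$.

### 4.2 Reduction to boxes

Apply Lemma 4(b) to $\langle x^{it}F^j\rangle$. Apart from the terms $J$, which are treated below, we must bound sums
$$\sum_{k,d,n}\frac{C(k,d)\Lambda(n)}{\sqrt{kdn}}\,I(v),\qquad v=\frac{xk}d\,n^{\pm1},\qquad C(k,d)\ll T^{o(1)}.$$
It suffices to show that they are $O(T^{1-\eta})$ for some $\eta>0$.

Split the variables into dyadic ranges, and let $Z$ be the product of their sizes. There are $L^{O(1)}$ boxes. Only those with $v\asymp T^j$ matter, and in each case below they satisfy $Z\ll T^2$. The error term of Lemma 4(b) therefore contributes $\ll T^{-1/2+o(1)}Z^{1/2}\ll T^{1/2+o(1)}$.

In the main term write $\sqrt\tau\,w(\tau)=\int W(s)\tau^{is}\,ds$, where $W$ is a Schwartz function. Since $\tau=v^{1/j}/T$ is a monomial, this separates the variables. A box then contributes
$$\ll T^{1/2}Z^{-1/2}\int|W(s)|\,|E(s)|\,ds.$$
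Here $E(s)$ is a sum of $e(jv^{1/j})$ over the box. Its coefficient is a function of $(k,d)$ times a function of $n$, each of size at most $T^{o(1)}$. Its phase has size $\asymp T$.

Call the box *good* if, for a fixed $\eta>0$,
$$E(s)\ll(1+|s|)\,T^{1/2-\eta}Z^{1/2}.$$
We show that all boxes are good.

When $\Phi\asymp T$, the bound (4.2) divided by $(TZ)^{1/2}$ is
$$\ll T^{o(1)}\Big\{\Big(\frac Z{TM}\Big)^{1/4}+\Big(\frac{MZ}{T^2}\Big)^{1/4}+\Big(\frac Z{TM}\Big)^{1/2}+\Big(\frac Z{T^2}\Big)^{1/2}\Big\}.$$
So a box whose sum has the form (4.2) is good if, for a fixed $\eta>0$,
$$Z/M\ll T^{1-\eta}\qquad\text{and}\qquad MZ\ll T^{2-\eta}.\tag{4.3}$$

### 4.3 The mean of $x^{it}F$ for the triangle

For either region we have $y=xk/d\ge T^{3/2}$. So $J(y)$ and $I(yn)$ are negligible, and the phase is $xk/(dn)$. The relevant boxes $k\sim K$, $d\sim D$, $n\sim N$ satisfy
$$N\asymp\frac{xK}{DT},\qquad Z=KDN\asymp\frac{xK^2}T.\tag{4.4}$$

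For $\mathcal R_1$ this gives $N\le T^{1-\varepsilon+o(1)}$, and also $KD\le T^{1/2-\varepsilon}$. By Cauchy's inequality,
$$|E|^2\ll T^{o(1)}N\sum_{(k,d),(k',d')}\Big|\sum_{n\sim N}e\Big(\frac xn\Big(\frac kd-\frac{k'}{d'}\Big)\Big)\Big|.$$
The fractions are reduced, so distinct ones are at least $1/(4D^2)$ apart.

Fix $k/d$. The diagonal term is $O(N)$. For the $r$-th nearest other fraction, (4.1) applies with $rT/(KD)\ll\Phi\ll T$. Summing over $r\ll KD$ gives
$$\ll KD\sqrt T+NKD/\sqrt T\ll KD\sqrt T.$$
Hence
$$|E|^2\ll T^{o(1)}Z\big(N+KD\sqrt T\big)\ll ZT^{1-\varepsilon+o(1)},$$
and the box is good.

### 4.4 The mean of $x^{it}F$ for the rectangle

For $\mathcal R_2$, (4.4) gives $Z\ll T^{4/3-\varepsilon}$ and $N\gg T^{2/3}$.

In the main term, before splitting $n$ dyadically, apply Vaughan's identity [IK, §13.4] with $U=T^{1/3}$. For $n>U$ it reads
$$\Lambda(n)=\sum_{\substack{r\mid n\\r\le U}}\mu(r)\log\frac nr-\sum_{\substack{rr'\mid n\\r,r'\le U}}\mu(r)\Lambda(r')+\sum_{\substack{rr'\mid n\\r,r'>U}}\mu(r)\Lambda(r').$$
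Each of the three terms is a convolution over $n=ml$, with coefficients of size at most $T^{o(1)}$. In the first two, $m\le T^{2/3}$ and the coefficient of $l$ is $\log l$ or $1$. In the third, $m,l>T^{1/3}$.

Split into boxes with $m\sim N_1$ and $l\sim N_2$, and separate the variables as before. Then
$$T^{2/3}\ll N_1N_2\ll Z\ll T^{4/3-\varepsilon}.$$

Suppose first that one of $N_1,N_2$, say $M$, satisfies $T^{1/3}\ll M\ll T^{2/3}$. Merge the other variable with $d$, which changes the size of the coefficients by at most a divisor function. The sum then has the form (4.2), with $(\beta_1,\beta_2,\alpha)=(1,-1,-1)$, and (4.3) holds. This covers every box of the third convolution, by taking the smaller variable.

In the first two convolutions we have $N_1\le T^{2/3}$. If $N_1<T^{1/3}$, then $N_2\gg T^{1/3}$. So the only remaining case is $N_2>T^{2/3}$. Partial summation and (4.1) in the variable $l$ give
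$$E(s)\ll(1+|s|)\,T^{o(1)}\frac Z{N_2}\Big(\sqrt T+\frac{N_2}{\sqrt T}\Big)\ll(1+|s|)\,(TZ)^{1/2}\,T^{-\varepsilon/2+o(1)}.$$
These boxes are good too.

### 4.5 The mean of $x^{it}F^2$ for the rectangle

Now $j=2$. Expand $F^2$ and put $k=k_1k_2$ and $d=d_1d_2$. The coefficient of $(k/d)^{it}$ attached to the pair $(k,d)$ is $\ll T^{o(1)}(kd)^{-1/2}$, and
$$K\le T^{1/3-a-2\varepsilon},\qquad D\le T^{2(1+a)/3-2\varepsilon}.$$

Consider first the terms $I(y/n)$, together with $J(y)$, which we count as $n=1$. They are negligible unless $DN\asymp xK/T^2$. In that case $Z\asymp xK^2/T^2\ll T^{2/3}$. The trivial estimate bounds their contribution by $T^{1/2+o(1)}Z^{1/2}\ll T^{5/6+o(1)}$.

The terms $I(yn)$ have phase $2\sqrt{xkn/d}$, and $N\asymp T^2D/(xK)$. Apply (4.2) with $m=n$ and $(\beta_1,\beta_2,\alpha)=(\frac12,-\frac12,\frac12)$. We have
$$\frac ZN=KD\le T^{1-4\varepsilon},\qquad NZ\asymp\frac{T^4D^3}{x^2K}\ll T^{2-6\varepsilon+o(1)}.$$
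So (4.3) holds. This proves Proposition 6. ∎

## 5. Proof of Theorem 3

Put $a=A-2$ and $\lambda=V_1/V_2$. Choose a real $w^+\in C_c^\infty((0,\infty))$ with $w^+\ge|w|$ and $\int w^+\le\int|w|+\varepsilon$. Proposition 5 gives
$$\langle|1-\lambda F|^2\rangle_{w^+}=\Big(1-\frac{V_1^2}{V_2}\Big)\int w^++o(1).$$

**The triangle.** Proposition 6 and Cauchy's inequality give
$$|\langle x^{it}\rangle_w|=|\langle x^{it}(1-\lambda F)\rangle_w|+o(1)\le\Big(1-\frac{V_1^2}{V_2}\Big)^{1/2}\int w^++o(1).$$
Put $h=\frac12-a$. As $\varepsilon\to0$, we have $V_1\to h^2/4$, $\int\ell_1^2\to h^3/12$ and $\int\ell_2^2\to h^3/6$. Hence
$$\frac{V_1^2}{V_2}\to\frac{3h^2}{4(3+h)}=\frac{3(5-2A)^2}{8(11-2A)}.$$

**The rectangle.** For $A<7/3$, Proposition 6 allows us to insert the square:
$$|\langle x^{it}\rangle_w|=|\langle x^{it}(1-\lambda F)^2\rangle_w|+o(1)\le\Big(1-\frac{V_1^2}{V_2}\Big)\int w^++o(1).$$
For $[0,u]\times[0,v]$ we have $V_1=uv$ and $V_2=uv(1-u+v)$. So, as $\varepsilon\to0$,
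$$\frac{V_1^2}{V_2}\to\frac{(1-3a)(1+a)}{3(7+5a)}=\frac{(7-3A)(A-1)}{3(5A-3)}.$$
For $A\ge7/3$ the second entry in the definition of $c(A)$ is at least $1$ and plays no role.

This proves (1.2) for $w\in C_c^\infty((0,\infty))$. If $w$ is a Schwartz function or the indicator of $(0,1]$, approximate it in $L^1(0,\infty)$ by $w_0\in C_c^\infty((0,\infty))$. The formula for $N(T)$ gives $\langle1\rangle_{|w-w_0|}\to\int_0^\infty|w-w_0|$, so (1.2) holds for $w$ as well. The indicator function gives the bound for $S(x,2\pi T)$, which is equivalent to the stated bound. ∎

## 6. Proof of Theorem 1

We first verify (1.1). Let $\phi\ge0$ be smooth, with integral $1$, and supported in $[0,1]$ or in $[-1,0]$. Put $\widetilde\phi(z)=\int\phi(u)e^{zu}\,du$ and $\Delta=x^{-1/2}$. Von Mangoldt's formula gives
$$\int\psi(xe^{\Delta u})\phi(u)\,du=x\widetilde\phi(\Delta)-\sum_\rho\frac{x^\rho}\rho\widetilde\phi(\Delta\rho)+O(1).$$
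Use $\widetilde\phi(\Delta\rho)=1+O(\Delta|\rho|)$ for $|\gamma|\le\sqrt x$, and $\widetilde\phi(\Delta\rho)\ll1/(\Delta|\rho|)$ otherwise. Also $1/\rho=1/(i\gamma)+O(\gamma^{-2})$. The right side becomes $x$ plus the right side of (1.1). The left side is at least $\psi(x)$ for one choice of $\phi$ and at most $\psi(x)$ for the other. This proves (1.1).

Partial summation and the substitution $T=x^\alpha$ now give
$$\frac{|\psi(x)-x|}{\sqrt x\log^2x}\le2\int_0^{1/2}\frac{|S(x,x^\alpha)|}{x^\alpha\log x}\,d\alpha+o(1).$$
The integrand is uniformly bounded. Set $c(A)=1$ for $A\ge5/2$. By Theorem 3, the upper limit of the integrand for fixed $\alpha>0$ is at most $\alpha\,c(1/\alpha)/(2\pi)$. Fatou's lemma yields
$$\limsup_{x\to\infty}\frac{|\psi(x)-x|}{\sqrt x\log^2x}\le\frac1{8\pi}\Big(1-8\int_2^{5/2}\frac{1-c(A)}{A^3}\,dA\Big).\tag{6.1}$$
The triangle alone, which does not use (4.2), already makes this smaller than $1/(8\pi)$.

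For the stated constant, let
$$f(A)=\frac{A-1}{(5A-3)A^3}.$$
On $[2,\frac73]$ we have $(\log f)'\le\frac27-\frac97=-1$ and $(\log f)''>-1$. Hence $f$ is convex there. The weight $7-3A$ on this interval has mass $1/6$ and mean $19/9$. Jensen's inequality gives
$$8\int_2^{5/2}\frac{1-c(A)}{A^3}\,dA\ge\frac83\int_2^{7/3}(7-3A)f(A)\,dA\ge\frac49f\Big(\frac{19}9\Big)=\frac{810}{116603}>\frac1{144}.$$
With (6.1), this proves the bound for $\psi$. The bound for $\pi$ follows, because partial summation gives
$$\pi(x)-\operatorname{li}(x)=\frac{\psi(x)-x}{\log x}+O(\sqrt x).\qquad∎$$

## 7. Proof of Theorem 2

We follow [CMS], replacing their termwise estimate over the zeros by (1.2). We need two known facts.

First, by [CMS, Theorem 2(c.3) and §4.1], there is a real even $g\in C_c^\infty(\mathbb R)$ whose transform $G(\xi)=\int g(u)e(\xi u)\,du$ satisfies
$$\mathcal D:=G(0)-\frac{36}{11}\int_{|u|>1}\max(g(u),0)\,du>\frac{25}{21}\|G\|_1.$$
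Second, Iwaniec [I, Theorem 14] proved that
$$\pi(y+\sqrt y)-\pi(y)\le\Big(\frac{36}{11}+o(1)\Big)\frac{\sqrt y}{\log y}.$$

Suppose that the upper limit in Theorem 2 exceeds some $c>0$. Then there are arbitrarily large $x$ for which $[xe^{-\Delta},xe^\Delta]$ contains no prime, where $\Delta=c\log x/(2\sqrt x)$. Put $T=1/\Delta$. Then $x=T^{2+o(1)}$ and $\Delta\sqrt x=(c+o(1))L$.

Apply (2.1) to $u\mapsto g((u-\log x)/\Delta)$, whose transform is $H(t)=T^{-1}x^{it}G(t/2\pi T)$. We have
$$H(-i/2)=(cG(0)+o(1))L,\qquad H(i/2)=o(1).$$
The integral involving $\Omega$ is $o(1)$, by one integration by parts. Proper prime powers also contribute $o(1)$.

No prime has $|\log(p/x)|\le\Delta$. Cover the rest of the support by intervals $(y,y+\sqrt y\,]$, on each of which $\log(p/x)/\Delta$ varies by $O(1/L)$. Iwaniec's bound shows that the sum over primes is at most
$$\Big(\frac{36c}{11}\int_{|u|>1}\max(g(u),0)\,du+o(1)\Big)L.$$
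Consequently $\sum_\gamma H(\gamma)\ge(c\mathcal D+o(1))L$.

On the other hand, (1.2) with $A=2$ and the symmetry $\gamma\mapsto-\gamma$ give
$$\Big|\sum_\gamma H(\gamma)\Big|\le\Big(\frac{20}{21}\|G\|_1+o(1)\Big)L.$$
Thus $c\le\frac{20}{21}\|G\|_1/\mathcal D$. The right side is a fixed number smaller than $\frac{20}{21}\cdot\frac{21}{25}=\frac45$. ∎
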